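# Optimal-Degree Sparsifiers for Weighted Stochastic Matching with Small Edge Probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each edge of a known edge-weighted graph is realized independently with probability at least $p$. We show that there is a subgraph of maximum degree
$$O\!\left(\frac1{\varepsilon p}+\frac{\log^3(1/\varepsilon)}{\varepsilon^2}\right)$$
whose realized edges retain a $1-\varepsilon$ fraction of the expected maximum matching weight. This matches the known lower bound $\Omega(1/(\varepsilon p))$ up to a constant factor whenever $p\le\varepsilon/\log^3(1/\varepsilon)$. For weighted graphs, the best ratio previously known with degree polynomial in $1/p$ was $0.68$. For unweighted graphs, the best previous degree bound was $O(1/(\varepsilon^2p)+1/\varepsilon^3)$.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with weights $w\ge0$ and edge probabilities $\mathbf p=(p_e)$, where $p_e\ge p>0$. The realization $G_{\mathbf p}$ contains each edge $e$ independently with probability $p_e$. Write $\mu_w$ for the maximum weight of a matching, and put $\mathrm{OPT}=\mathbb E\,\mu_w(G_{\mathbf p})$.

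In *stochastic matching* we choose a subgraph $Q$ of small maximum degree without seeing the realization. Its approximation ratio is $\mathbb E\,\mu_w(Q\cap G_{\mathbf p})/\mathrm{OPT}$.

### Previous results

The problem was introduced by Blum et al. [1]. Behnezhad, Farhadi, Hajiaghayi and Reyhani [2] proposed the *sample-and-union* algorithm, in which $Q$ is the union of maximum weight matchings of $R$ independent simulated realizations. The table lists their result and the main subsequent ones for general graphs.

| Reference | Graphs | Ratio | Maximum degree |
|---|---|---|---|
| Behnezhad et al. [2] | weighted | $0.501$ | $O(\log(1/p)/p)$ |
| Dughmi, Kalayci, Patel [3] | weighted | $0.536$ | $O(1/p)$ |
| Derakhshan, Saneian [4] | weighted | $0.68$ | $O(1/p)$ |
| Behnezhad, Derakhshan [5] | weighted | $1-\varepsilon$ | $O_{\varepsilon,p}(1)$, superpolynomial in $1/p$ |
| Behnezhad et al. [2] | unweighted | $0.6568$ | $O(\log(1/p)/p)$ |
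| Behnezhad, Derakhshan, Hajiaghayi [6] | unweighted | $1-\varepsilon$ | quasipolynomial in $1/p$ for fixed $\varepsilon$ |
| Azarmehr, Behnezhad, Ghafari, Rubinfeld [7] | unweighted | $1-\varepsilon$ | $(1/p)^{\exp(\tilde O(1/\varepsilon))}$ |
| Behnezhad [8] | unweighted | $1-\varepsilon$ | $O(1/(\varepsilon^2p)+1/\varepsilon^3)$ |

The main theorem of [8] gives degree $O(\log(1/\varepsilon)/(\varepsilon^4p))$. The table shows the sharper bound stated there for a modified algorithm. That paper also gives a lower bound of $\Omega(1/(\varepsilon p))$.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2]$, every weighted instance has a subgraph $Q$ of maximum degree
$$O\!\left(\frac1{\varepsilon p}+\frac{\log^3(1/\varepsilon)}{\varepsilon^2}\right)$$
with $\mathbb E\,\mu_w(Q\cap G_{\mathbf p})\ge(1-\varepsilon)\mathrm{OPT}$. A randomized algorithm, polynomial in the input size, $1/\varepsilon$ and $1/p$, outputs a $Q$ that always satisfies the degree bound and achieves this ratio in expectation.

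All implied constants are absolute. Theorem 1 improves on previous work in three ways.

1. For weighted graphs, it gives the first $(1-\varepsilon)$-approximation with degree polynomial in $1/p$. The dependence is linear.
2. For unweighted graphs, it improves the two terms of the bound in [8] by factors of $1/\varepsilon$ and $1/(\varepsilon\log^3(1/\varepsilon))$ respectively.
3. Together with the lower bound, it shows that **the optimal degree is $\Theta(1/(\varepsilon p))$** for $\varepsilon\le1/8$ and $p\le\varepsilon/\log^3(1/\varepsilon)$, with or without weights.

For larger $p$ a gap remains. When $p=1/2$, the optimal degree lies between $\Omega(1/\varepsilon)$ and $O(\log^3(1/\varepsilon)/\varepsilon^2)$.

The proof also raises the weighted guarantee of the unmodified algorithm of [2] from $0.501$ to $1-\varepsilon$, and removes its $\log(1/p)$ factor.

**Theorem 2.** On weighted graphs, sample-and-union with any fixed tie-breaking rule achieves expected ratio $1-\varepsilon$ with
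$$R=O\!\left(\frac{\log(1/\varepsilon)}{\varepsilon^2p}+\frac{\log^4(1/\varepsilon)}{\varepsilon^3}\right).$$

### Method and credit

As in [2], we keep the edges that the optimum uses often and subsample the rest. As in [6], the difficulty is that the vertices left available by the frequent edges may be strongly correlated. The proof has three parts.

**Decorrelation (Section 3).** We determine edge realizations and vertex availabilities one at a time, in an adaptive order that depends on the weights. Each step switches a single alternating path. Behnezhad [8] also bounds correlations by combining a martingale with the fact that an alternating path has only two ends. His lemma preserves vertex marginals. Ours nearly preserves the matching weight and also controls third moments. The random switches are in the spirit of swap rounding [9].

**Augmentation (Section 4).** We use spare edge probability to increase edge marginals by prescribed amounts. We normalize by availability probabilities, as in [6] and in contention resolution [10]. A vertex that is rarely available may instead be taken from its current partner.

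**Scheduling (Section 5).** A peeling argument organizes the augmentations into $O(\log(1/\varepsilon))$ phases in such a way that the leading term of the degree has no logarithmic factor.

## 2. Achievable vectors

An *arc* $v\to u$ is an oriented edge with *tail* $v$ and *head* $u$. For a vector $x$ on edges or arcs, $x(v)$ is the sum of its entries incident to $v$, in either direction. A vector on arcs is viewed as a vector on edges by adding the two orientations. Write $t_+=\max(t,0)$.

For $\lambda\in\mathbb R_{\ge0}^E$, let $G_\lambda$ contain each edge $e$ independently with probability $\min(1,\lambda_e)$. Let $\mathcal A(\lambda)$ be the set of vectors $(\Pr[e\in M])_{e\in E}$, where $M\subseteq G_\lambda$ is a random matching that may use additional randomness. We use four standard facts.

* **(A1)** $\mathcal A(\lambda)$ is compact, convex and increasing in $\lambda$. It is down-closed: if $0\le x'\le x\in\mathcal A(\lambda)$, then $x'\in\mathcal A(\lambda)$.
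* **(A2)** A vector $x\ge0$ lies in $\mathcal A(\lambda)$ if and only if $w\cdot x\le\mathbb E\,\mu_w(G_\lambda)$ for all $w\ge0$. This follows by separation, since down-closure allows a nonnegative separating functional.
* **(A3)** If $\lambda,t\in[0,1]^E$ and $x\in\mathcal A(\lambda)$, then $(t_ex_e)_e\in\mathcal A((t_e\lambda_e)_e)$. To see this, keep each edge independently with probability $t_e$.
* **(A4)** The union of independent copies of $G_\lambda$ and $G_\rho$ can be coupled to lie inside $G_{\lambda+\rho}$.

If $x\in\mathcal A(\mathbf p)$ is supported on $Q$, then $\mathbb E\,\mu_w(Q\cap G_{\mathbf p})\ge w\cdot x$.

## 3. Decorrelation

If $a\in\{0,1\}^V$ has independent coordinates with mean $\alpha$, then $\mathbb E\Psi(a)=\Psi(\alpha)$ for every multilinear $\Psi$. The next lemma gives an approximate, one-sided version of this for the vertices left available by a matching. We write $\partial_S$ for the mixed partial derivative in the variables of $S$.

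**Lemma 3.** Let $y\in\mathcal A(\lambda)$, $w\ge0$, $0<\delta\le1$ and $0\le\alpha_v\le1-y(v)$. Let $\Psi$ be a multilinear polynomial of degree at most three in variables $(m_v)_{v\in V}$. For each $v$, let $h_v$ be an affine function that is nonnegative on $[0,1]^V$ and does not depend on $m_v$. Suppose that for all $m\in[0,1]^V$,
$$|\partial_S\Psi(m)|\le\max_{v\in S}h_v(m)\qquad(|S|\in\{2,3\}),\tag{1}$$
$$|\partial_uh_v|\le\tfrac12\max\{h_u(m),h_v(m)\}\qquad(u\ne v).\tag{2}$$
Then there are a random matching $M\subseteq G_\lambda$ and a random $a\in\{0,1\}^V$ such that $M$ covers no vertex with $a_v=1$, $\mathbb Ea=\alpha$, $\Pr[e\in M]\le y_e$ for all $e$, and
$$\mathbb E\Big[w(M)+\Psi(a)+\frac{16}{\delta}\sum_va_vh_v(a)\Big]\ge(1-\delta)\,w\cdot y+\Psi(\alpha).\tag{3}$$

**Proof.** We may assume $\lambda\le1$. Give every vertex two loops of weight zero, one *open* and one *closed*. Each loop covers its vertex once. A *configuration* $\sigma$ is a set of edges and loops covering every vertex exactly once. Put $a_v(\sigma)=1$ if $\sigma$ contains the open loop at $v$, and $a_v(\sigma)=0$ otherwise.

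Each component of the symmetric difference of two configurations is an alternating cycle or an alternating path with a loop at each end. In particular, it contains at most two loops. Switching a component in either configuration gives another configuration.

A *plan* consists of a set of *fixed* edges and vertices and a distribution of pairs $(\omega,\sigma)$, where $\omega\in\{0,1\}^E$ and every edge $e\in\sigma$ has $\omega_e=1$. We require that:

* $\omega_e$ is constant for each fixed edge $e$;
* $a_v(\sigma)$ is constant for each fixed vertex $v$;
* the bits $\omega_e$ of unfixed edges are independent with means $\lambda_e$.

Initially nothing is fixed. We take a random matching with marginals $y$ and give each uncovered vertex $v$ its open loop with probability $\alpha_v/(1-y(v))$, and its closed loop otherwise.

For the current plan, let $m=\mathbb E\,a(\sigma)$ and $\bar y_e=\Pr[e\in\sigma]$. A step fixes one more edge or vertex. It constructs two plans, called children $0$ and $1$, and moves to child $i$, where $i\sim\mathrm{Bernoulli}(\beta)$. Let $m^i$ be the mean of $a$ in child $i$, and put $\Delta=m^1-m^0$. If $\beta\in\{0,1\}$ below, we simply declare the item fixed and change nothing else.

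*Fixing an edge $e$.* Let $\beta=\lambda_e$. Draw all the bits other than $\omega_e$. Given these bits, draw $\sigma^0$ and $\sigma^1$ from the plan conditioned on $\omega_e=0$ and $\omega_e=1$ respectively. If $e\in\sigma^1$, let $C$ be the component of $\sigma^0\triangle\sigma^1$ containing $e$. Otherwise let $C=\emptyset$.

Draw an independent $j\sim\mathrm{Bernoulli}(\beta)$. Child $i$ is the law of the following pair: the drawn bits together with $\omega_e=i$, and the configuration that agrees with $\sigma^i$ on $C$ and with $\sigma^j$ off $C$.

Child $0$ never uses $e$, and the open loops of fixed vertices are unaffected. So both children are plans. Since $i$ and $j$ have the same law, the step preserves $m$ and $\bar y$ in expectation. Since $C$ has at most two loops,
$$\|\Delta\|_1\le2\Pr[e\in\sigma^1]=2\bar y_e/\beta\le2.\tag{4}$$

*Fixing a vertex $v$.* Let $\beta=m_v$. Draw $(\omega^0,\sigma^0)$ and $(\omega^1,\sigma^1)$ independently from the plan conditioned on $a_v=0$ and $a_v=1$ respectively. Follow the path in $\sigma^0\triangle\sigma^1$ that starts with the open loop at $v$. If it contains an unfixed edge, take the first one and, in the configuration containing it, replace it by the closed loops at its ends.

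Call the resulting configurations $\tilde\sigma^0,\tilde\sigma^1$. If the path has no unfixed edge, they are just $\sigma^0,\sigma^1$. Let $C$ be the component of $\tilde\sigma^0\triangle\tilde\sigma^1$ containing the open loop at $v$. Every edge of $C$ is fixed, and hence is present in both $\omega^0$ and $\omega^1$.

Draw an independent $j\sim\mathrm{Bernoulli}(\beta)$. Child $i$ is the law of
$$(\omega^j,\sigma^j)\ \text{ if }j=i,\qquad(\omega^j,\tilde\sigma^j\triangle C)\ \text{ if }j\ne i.$$
This is a plan in which $a_v=i$, because $\omega^j$ has the same law as $\omega$ in the parent.

The outcomes $(i,j)=(0,1)$ and $(1,0)$ both have probability $\beta(1-\beta)$. Switching $C$ in both $\tilde\sigma^0$ and $\tilde\sigma^1$ preserves the sum of their indicator vectors. So, in expectation, the step preserves $m$, does not increase any $\bar y_e$, and decreases $w\cdot\bar y$ by at most $\beta W$. Here $W$ is the largest weight of an unfixed edge, or $0$ if there is none. Moreover,
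$$\Delta_v=1,\qquad\sum_{u\ne v}|\Delta_u|\le1.\tag{5}$$

*The order of the steps.* Let $h^*$ be the maximum of $h_v(m)$ over unfixed vertices, or $0$ if there are none. If some unfixed edge has $\delta w_e\ge4h^*$, fix such an edge. Otherwise fix a vertex attaining $h^*$. Continue until everything is fixed. Then draw $(\omega,\sigma)$ from the final plan, let $M$ be the set of edges of $\sigma$, and let $a=a(\sigma)$.

Every step preserves the law of $\omega$ on average, so the final $\omega$ is distributed as $G_\lambda$. The process $m$ is a martingale ending at $a$, and each $\bar y_e$ is a supermartingale. This proves all the claims except (3).

*The loss in one step.* The new mean is $m+(i-\beta)\Delta$, where $\|\Delta\|_1\le2$ and $\Delta$ vanishes on previously fixed vertices. Expand $\Psi$ around $m$. The linear term has mean zero, and $\mathbb E|i-\beta|^3\le\mathbb E|i-\beta|^2\le\beta$. By (1), the expected decrease of $\Psi(m)$ is at most
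$$\beta h^*\Big(\frac{\|\Delta\|_1^2}{2}+\frac{\|\Delta\|_1^3}{6}\Big)\le2\beta h^*\|\Delta\|_1.$$

Consider the potential $w\cdot\bar y+\Psi(m)$. By (4), fixing $e$ decreases it in expectation by at most $4h^*\bar y_e\le\delta w_e\bar y_e$. By optional stopping, the expected total loss over all edge steps is at most $\delta\,w\cdot y$.

When we fix $v$, we have $W\le4h^*/\delta$. So the expected decrease is at most $4\beta h^*+4\beta h^*/\delta\le8\beta h^*/\delta$. On the other hand, $h_v$ is affine and $m$ is a martingale. Conditional on the history before this step, (2) and (5) therefore give
$$\mathbb E[a_vh_v(a)]=\beta h_v(m^1)\ge\beta h^*/2.$$
Thus the expected total loss over all vertex steps is at most $(16/\delta)\,\mathbb E\sum_va_vh_v(a)$. This proves (3). ∎

## 4. Augmentation

Set $K=2^{12}$. The next lemma adds a vector $r$ to an achievable vector, at the cost of some additional edge probability.

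**Lemma 4.** Let $y\in\mathcal A(\lambda)$, let $r\ge0$ be a vector on arcs, and let $F$ be a set of arcs. Let $\alpha_v>0$ and $0<\delta\le\delta_v\le1/2$ for all $v$. Suppose that:

* **(a)** $y(v)+r(v)+\alpha_v\le1$ and $r(v)\le\alpha_v$ for every $v$;
* **(b)** $r_f\le2^{-14}\delta^2\alpha_v$ for every arc $f=v\to u$;
* **(c)** for every $u$, the arcs of $F$ with head $u$ have total $r$-value at most $\delta_u$.

For $f=v\to u$, put
$$\rho_f=\begin{cases}r_f/\alpha_v,&f\in F,\\ r_f/(\alpha_u\alpha_v),&f\notin F.\end{cases}$$
Then the vector with entries $\big(1-K(\delta_u+\delta_v)\big)_+\,(y+r)_{uv}$ lies in $\mathcal A(\lambda+K\rho)$.

**Proof.** It suffices to prove the following smaller step.

> **Claim.** Assume (b), $y(v)+\alpha_v\le1$ and $r(v)\le\alpha_v/4$. Assume that the support of $r$ contains no two opposite arcs. Assume also that either $F=\emptyset$, or $F$ contains the support of $r$ and (c) holds with $\delta_u/4$ in place of $\delta_u$. Then the vector with entries $(1-\delta_u-\delta_v)y_{uv}+r_{uv}/256$ lies in $\mathcal A(\lambda+\rho)$.

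Indeed, split $r$ into four parts, according to membership in $F$ and to direction relative to a fixed ordering of $V$. For each part $r'$, apply the Claim $1024$ times with $r'/4$. The current vector never exceeds $y+r$, so (a) permits every application. There are $K$ applications, they use additional probability at most $K\rho$, and $(1-\delta_u-\delta_v)^K\ge1-K(\delta_u+\delta_v)$.

We prove the Claim using (A2), so fix an arbitrary $w\ge0$. Below, only arcs in the support of $r$ are considered.

*An auxiliary graph.* Order the arcs by nonincreasing weight. Among the arcs with head $u$, take the longest prefix of total $r$-value at most $\delta_u/4$, and call its arcs *preempting*. The other arcs are *regular*. Every arc of $F$ is preempting.

Create a twin $u^*$ of each vertex $u$, and set $\alpha_{u^*}=\delta_u$. For $e=v\to u$, let $\hat e=\{v,u^*\}$ if $e$ is preempting, and $\hat e=\{v,u\}$ if $e$ is regular. The pairs $\hat e$ form a simple graph $\hat G$. The total $r$-value at each vertex $s$ of $\hat G$ is at most $\alpha_s/4$. Define
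$$\tau_e=\frac{r_e}{\prod_{s\in\hat e}\alpha_s},\qquad\tau=2^{-14}\delta.$$
The head $u$ of a regular arc has $\alpha_u\ge4r(u)>\delta_u\ge\delta$. Hence (b) gives $\tau_e\le\tau$ for every arc.

Let $b_u$ be the maximum of $w_e\tau_e$ over regular arcs with head $u$, or $0$ if there are none. If $e_0$ is the first regular arc into $u$, then (b) gives $\alpha_ub_u\le\tau\delta w_{e_0}$. The arcs into $u$ up to and including $e_0$ have total $r$-value more than $\delta/4$, and each has weight at least $w_{e_0}$. Summing over $u$,
$$\sum_u\alpha_ub_u\le4\tau\,w\cdot r.\tag{6}$$

Extend any $m\in[0,1]^V$ by the constants $m_{u^*}=\delta_u$, and write $m_S=\prod_{s\in S}m_s$. Define
$$P(m)=\sum_ew_e\tau_em_{\hat e},\qquad T(m)=\sum_{\{e,f\}:\,|\hat e\cap\hat f|=1}\min(w_e,w_f)\,\tau_e\tau_f\,m_{\hat e\cup\hat f}.$$
These polynomials are multilinear of degree at most three. Using $\min(w_e,w_f)\le(w_e+w_f)/2$,
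$$P(\alpha)=w\cdot r,\qquad T(\alpha)\le\sum_s\sum_{e:\,s\in\hat e}\frac{w_er_e}{2}\cdot\frac14=\frac{w\cdot r}{4}.\tag{7}$$

*Extending one matching.* Fix a matching $M$ and $a\in\{0,1\}^V$ such that $M$ covers no vertex with $a_v=1$. We show that
$$\mathbb E\,\mu_w(M\cup G_\rho)\ge\sum_{uv\in M}w_{uv}\Big(1-\frac{\delta_u+\delta_v}{8}\Big)+\frac{P(a)-T(a)}{32}.\tag{8}$$

Let $A_v=a_v$ for $v\in V$, and let the $A_{u^*}\sim\mathrm{Bernoulli}(\delta_u)$ be independent. Put
$$X_e=\tau_eA_{\hat e}\Big(1-\sum_{f\text{ before }e,\ \hat f\cap\hat e\ne\emptyset}\tau_fA_{\hat f}\Big)_+,\qquad x_e=\mathbb EX_e.$$
Dropping the positive part shows that $w\cdot x\ge P(a)-T(a)$. For $e=v\to u$ we have $x_e\le r_e/\alpha_v$ if $e$ is preempting, and $x_e\le r_e/(\alpha_u\alpha_v)$ if $e$ is regular. In both cases $x_e\le\rho_e$.

At each vertex $s$ of $\hat G$, the sum of the $X_e$ is at most $(1+\tau)A_s\le2A_s$. To see this, consider the last arc at $s$ with $X_e>0$. In the original graph, therefore, $x(u)\le2a_u+2\delta_u\le4$. If $M$ covers $u$, then $x(u)\le2\delta_u$.

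Thin $G_\rho$ so that each $e$ appears independently with probability $x_e/16$. Add the isolated edges of this thinned graph to $M$, and remove the old edges that they touch. An edge $e$ is added with probability at least $(x_e/16)(1-8/16)=x_e/32$. An edge $uv\in M$ is removed with probability at most $(\delta_u+\delta_v)/8$. This proves (8).

*Choosing $M$ and $a$.* We apply Lemma 3 with
$$\Psi=\frac{P/2-T}{32},\qquad h_v=b_v+\tau\,\partial_vP.$$
For distinct $u,v\in V$ we have $0\le\partial_u\partial_vP\le\max(b_u,b_v)$. This gives (2).

The terms of $\partial_u\partial_vT$ come from two-edge paths in $\hat G$ on vertex sets $\{u,v,s\}$. For each $s$ there are at most three such paths. The two that use $us$ contribute at most $\tau w_{us}\tau_{us}m_s$ each. The third contributes at most $\tau w_{vs}\tau_{vs}m_s$. Hence
$$0\le\partial_u\partial_vT\le2\tau\,\partial_uP+\tau\,\partial_vP\le3\max(h_u,h_v).$$
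For $S\subseteq V$ with $|S|=3$, at most three paths contribute to $\partial_ST$, and all their arcs are regular. So $0\le\partial_ST\le3\tau\max_{v\in S}b_v$. These bounds give (1).

Let $(M,a)$ be supplied by Lemma 3. By (6) and the inequality $\sum_va_v\partial_vP(a)\le2P(a)$,
$$\frac{16}{\delta}\,\mathbb E\sum_va_vh_v(a)\le\frac{w\cdot r}{256}+\frac{\mathbb EP(a)}{512}.$$
By (7), $\Psi(\alpha)\ge w\cdot r/128$. Substituting into (3) and using $P\ge0$,
$$\mathbb E\Big[w(M)+\frac{P(a)-T(a)}{32}\Big]\ge(1-\delta)\,w\cdot y+\frac{w\cdot r}{256}.$$

Now use (8) with an independent $G_\rho$, together with $\Pr[e\in M]\le y_e$ and (A4). Since $\delta+(\delta_u+\delta_v)/8\le\delta_u+\delta_v$, we obtain
$$\mathbb E\,\mu_w(G_{\lambda+\rho})\ge\sum_{uv}w_{uv}(1-\delta_u-\delta_v)y_{uv}+\frac{w\cdot r}{256}.$$
The vector $\rho$ does not depend on $w$, so the Claim follows from (A2). ∎

## 5. The completion theorem

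In this section and the next, let
$$0<\varepsilon\le2^{-17},\qquad k=\lceil2\log_2(14/\varepsilon)\rceil,\qquad B=\Big\lceil2^{24}\Big(\frac1{\varepsilon p}+\frac{k^3}{\varepsilon^2}\Big)\Big\rceil.$$
Note that $k\varepsilon\le1$ and $2^{-k}\le\varepsilon$.

The next theorem says that a sufficiently spread-out vector $z$ can be added to an achievable vector $y$ with little loss, provided the vertex capacities allow it.

**Theorem 5.** Let $H,N\subseteq E$ be disjoint. Let $y\in\mathcal A(\mathbf p)$ be supported on $H$, let $z\ge0$ be supported on $N$, and assume $y(v)+z(v)\le1$ for all $v$. Suppose there are numbers $c_v\ge\varepsilon/B$ such that
$$y_{uv}\ge\max(c_u,c_v)\ \ (uv\in H),\qquad z_{uv}\le\max(c_u,c_v)\ \ (uv\in N),\tag{9}$$
$$Bc_v\le1-y(v)+c_v\deg_H(v)\qquad(v\in V).\tag{10}$$
Then $(1-20K\varepsilon)(y+z)\in\mathcal A(\mathbf p)$.

The idea is to withdraw part of $y$ so that each vertex $v$ has availability $\Omega(Bc_v)$. We then add $z$ and restore the withdrawn part using Lemma 4.

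**Proof.**

**Step 1: peeling.** Replace every edge of $H$ by its two arcs. The *level* of $f=v\to u$ is
$$\ell(f)=\min\{k,\lfloor\log_2(y_{uv}/c_v)\rfloor\}\ge0.$$
For $0\le i\le k$, put $\theta_i=2^{-i/3}+1/k$. This sequence is decreasing and has sum less than $7$.

Initially all these arcs are *live*. Apply the following rules as long as possible, each time to a nonempty set of arcs.

* If fewer than $\theta_iB/14$ live arcs have tail $v$ and level at least $i$, mark them all *discarded*.
* If the live arcs with head $u$ and level at least $i$ satisfy $\sum_fc_{\mathrm{tail}(f)}<\theta_i\varepsilon$, mark them all *sponsored*.

Marked arcs cease to be live. Each rule is used at most once for each pair of a vertex and an index $i$. At the end, therefore:

* **(P1)** Each vertex is the tail of at most $B/2$ discarded arcs.
* **(P2)** The sponsored arcs into any vertex satisfy $\sum_fc_{\mathrm{tail}(f)}\le7\varepsilon$.
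* **(P3)** Let $v\to u$ be live with level at least $i\ge0$. Then at least $\theta_iB/14$ live arcs of level at least $i$ leave $v$. The live arcs of level at least $i$ into $u$ satisfy $\sum_fc_{\mathrm{tail}(f)}\ge\theta_i\varepsilon$.

No live arc has level $k$. Otherwise (P3) would give, at its tail,
$$y(v)\ge2^kc_v\theta_kB/14\ge2^{2k/3}\varepsilon/14>1.$$

**Step 2: masses and probability budgets.** Orient each edge of $N$ away from an endpoint with the larger $c$-value. Give arcs a *base* $b_f$ and a *mass* $x_f$ as follows.

* An arc on $e\in N$ has $x_f=b_f=z_e$.
* A sponsored arc with tail $v$ has $x_f=b_f=c_v/2$.
* A live arc with tail $v$ has $b_f=c_v/2$. The live arcs on an edge $e$ share equally the amount $y_e$ minus the sponsored mass on $e$.

Discarded arcs play no further role. In every case $b_f\le c_{\mathrm{tail}(f)}$. A live arc on $e$ has $y_e/2\le x_f\le y_e$, and so
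$$2^{\ell(f)}b_f\le x_f<2^{\ell(f)+2}b_f.\tag{11}$$

Put $y^{\rm in}=y+z-x$. This vector is nonnegative, is supported on $H$, and is at most $y$. By (A3), it is achievable using probability $p_ey^{\rm in}_e/y_e$ on each $e\in H$ and probability zero elsewhere.

Divide the unused probability among the arcs. An arc $f$ on $e\in H$ gets a *budget* of $p_ex_f/y_e$, and an arc on $e\in N$ gets $p_e$. Live arcs and arcs on $N$ thus have budget at least $p/2$.

**Step 3: the schedule.** For $-k\le i\le k+1$, define
$$x^i_f=\min(x_f,2^ib_f),\qquad\alpha^i_v=x^i(v)+\min(1,2^i)\big(1-y(v)-z(v)\big).$$
By (11), $x^{k+1}=x$. For $i\le0$ we have $x^i=2^ib$ and $\alpha^i=2^i\alpha^0$. By (P1) and (10),
$$\alpha^0_v\ge1-y(v)+\frac{c_v}{2}\Big(\deg_H(v)-\frac B2\Big)_+\ge\frac{Bc_v}{4}.\tag{12}$$
In particular, all the $\alpha^i_v$ are positive.

Starting from $y^{\rm in}$, run phases $i=k,k-1,\dots,-k$. Phase $i$ applies Lemma 4 with
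$$r=x^{i+1}-x^i,\qquad\alpha=\alpha^i,\qquad\delta=\varepsilon/k.$$
There is one exception. For a sponsored arc $f$ on $e$, let $t_f=x_f/y_e$. This arc takes part only in the first $\min(k,\lfloor t_f/\varepsilon\rfloor)$ phases with $i<0$. Afterwards we set $r_f=0$.

Before phase $i$, the current vector is at most $y+z-x^{i+1}$. Also $r\le x^{i+1}-x^i\le x^i$. These inequalities give condition (a). We next specify $F$ and the $\delta_u$, verify (b) and (c), and bound the probability used.

*Phases $i\ge0$.* Take $F=\emptyset$ and $\delta_u=\delta$. Suppose $f=v\to u$ has $r_f>0$. Then $f$ is live, and $\ell(f)\ge i-1$ by (11). Apply (P3) at level $\min(i,\ell(f))$. Every arc $g$ counted there has $x^i_g\ge2^{i-1}b_g$, so
$$\alpha^i_v\ge\frac{2^ic_v\theta_iB}{56},\qquad\alpha^i_u\ge\frac{2^i\theta_i\varepsilon}{4}.$$
Since $r_f\le2^ic_v$,
$$\frac{r_f}{\alpha^i_v}\le\frac{56k}{B}\le2^{-14}\delta^2,\qquad\rho_f\le\frac{224}{2^i\theta_i^2\varepsilon B}\le\frac{224\cdot2^{-i/3}}{\varepsilon B}.$$
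So (b) holds. The sum of $\rho_f$ over these phases is at most $1120/(\varepsilon B)$.

*Phases $i<0$.* By (12), every arc $f=v\to u$ has $r_f/\alpha^i_v\le4/B$, so (b) holds. Call $u$ *depleted* if $\alpha^i_u\le\varepsilon$. Let $F$ consist of the sponsored arcs and the arcs with depleted heads. Set
$$\delta_u=\delta+4\varepsilon2^i+\alpha^i_u\,\mathbf 1[u\text{ is depleted}]\le4\varepsilon.$$
Condition (c) follows from (P2) and $r(u)\le\alpha^i_u$.

While $f\in F$, we have $\rho_f\le4/B$. Otherwise $\rho_f\le4/(B\alpha^i_u)$ with $\alpha^i_u>\varepsilon$, and $\alpha^i_u$ halves from each phase to the next. The sum of $\rho_f$ over the negative phases is therefore at most
$$\frac{4k}{B}+\frac{8}{\varepsilon B}\le\frac{12}{\varepsilon B}.$$

**Step 4: totals.** A live arc or an arc on $N$ uses probability at most $1132K/(\varepsilon B)\le p/2$. A sponsored arc uses at most $(t_f/\varepsilon)\cdot4K/B\le pt_f$. All budgets are respected, so the final vector lies in $\mathcal A(\mathbf p)$.

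Now consider the mass that is never added. An arc that takes part in all $k$ negative phases leaves $2^{-k}b_f\le\varepsilon x_f$. A sponsored arc on $e$ that stops earlier leaves
$$y_et_f2^{-\lfloor t_f/\varepsilon\rfloor}\le\varepsilon y_e,$$
because $s\le2^{\lfloor s\rfloor}$ for all $s\ge0$. Each edge has at most two arcs, so $y^{\rm in}$ plus all the increments $r$ is at least $(1-2\varepsilon)(y+z)$.

Finally, for each $u$ the sum of $\delta_u$ over all phases is at most $(2k+1)\delta+4\varepsilon+2\varepsilon\le9\varepsilon$. So on each edge, the loss factors from Lemma 4 have product at least $1-18K\varepsilon$. The final vector is therefore at least $(1-20K\varepsilon)(y+z)$, and down-closure completes the proof. ∎

## 6. The sparsifiers

We prove both theorems with ratio $1-O(\varepsilon)$. Rescaling $\varepsilon$ by an absolute constant gives the stated forms.

Let $q^*\in\mathcal A(\mathbf p)$ be the vector of edge marginals of a maximum weight matching of $G_{\mathbf p}$, so that $w\cdot q^*=\mathrm{OPT}$. Put $q=(1-\varepsilon)q^*$. Then $q(v)\le1-\varepsilon$ for all $v$.

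**Lemma 6.** Let $L\subseteq E$. Let $Z_e\in[0,1/B]$, for $e\in L$, be random variables with $\mathbb EZ_e\le q_e$. Suppose that variables on distinct edges sharing a vertex have nonpositive covariance. Then there is a random vector $z$ with $0\le z\le Z$ such that
$$z(v)\le A_v:=\varepsilon+\sum_{e\in L,\,e\ni v}q_e\quad\text{for all }v,\qquad\mathbb E\,w\cdot(Z-z)\le\varepsilon\,w\cdot q.$$

**Proof.** Separately at each $v$, remove mass from $Z$, lightest edges first, until at most $A_v$ remains. Let $z_e$ be the smaller of the two values left by the endpoints of $e$.

Let $L_t$ be the set of edges of $L$ at $v$ with weight greater than $t$, and let $Y_t=\sum_{e\in L_t}Z_e$. The weight removed at $v$ is $\int_0^\infty(Y_t-A_v)_+\,dt$. We have $A_v\ge\mathbb EY_t+\varepsilon$, and $(s-\varepsilon)_+\le s^2/(4\varepsilon)$ for all real $s$. Hence
$$\mathbb E(Y_t-A_v)_+\le\frac{\operatorname{Var}Y_t}{4\varepsilon}\le\frac1{4\varepsilon B}\sum_{e\in L_t}q_e.$$
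Integrating over $t$ and summing over $v$ bounds the expected loss by $w\cdot q/(2\varepsilon B)\le\varepsilon\,w\cdot q$. ∎

### Proof of Theorem 1

Construct $Q$ as follows.

1. For each $v$, let $c_v>0$ solve
$$Bc_v=\varepsilon+\sum_{e\ni v}\min(q_e,c_v).\tag{13}$$
For $e=uv$, put $c_e=\max(c_u,c_v)$.
2. Let $H=\{e:q_e\ge c_e\}$ and $L=E\setminus H$.
3. Sample each $e\in L$ independently with probability $q_e/c_e$.
4. Let $N$ consist of the sampled edges whose endpoints each meet at most $2B+1$ sampled edges. Output $Q=H\cup N$.

The right side of (13), divided by $c_v$, is continuous and strictly decreasing from $\infty$ to $0$. So the solution exists and is unique. It satisfies $\varepsilon/B\le c_v\le1/B$.

Equation (13) also gives $\sum_{e\ni v}\min(1,q_e/c_e)\le B$. Thus $\deg_H(v)\le B$, and $Q$ has maximum degree at most $3B+1$.

Let $y$ be the restriction of $q$ to $H$. For $e\in L$, put $Z_e=c_e\mathbf 1[e\text{ is sampled}]$. Take $z$ from Lemma 6 and then set it to zero outside $N$.

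Given that $e$ is sampled, the number of other sampled edges at either endpoint has mean and variance at most $B$. By Chebyshev's inequality, step 4 rejects $e$ with conditional probability at most $2/B\le\varepsilon$. Therefore
$$\mathbb E\,w\cdot(y+z)\ge(1-2\varepsilon)\,w\cdot q.$$

For every outcome of the sampling, $y(v)+z(v)\le q(v)+\varepsilon\le1$, and (9) holds. Condition (10) follows from (13):
$$Bc_v\le\varepsilon+\sum_{e\in L,\,e\ni v}q_e+c_v\deg_H(v)\le1-y(v)+c_v\deg_H(v).$$
Apply Theorem 5 to each outcome. Since $y+z$ is supported on $Q$,
$$\mathbb E\,\mu_w(Q\cap G_{\mathbf p})\ge(1-O(\varepsilon))\,w\cdot q^*.\tag{14}$$
In particular, some outcome $Q$ achieves this value.

*Running time.* The proof of (14) used only that $q^*\in\mathcal A(\mathbf p)$, so an underestimate of $q^*$ suffices. Put $\xi=\varepsilon p/|E|$. Compute maximum weight matchings of $O(\xi^{-2}\log(|E|/\varepsilon))$ simulated realizations, and let $\tilde q$ be their empirical marginals. Use $\hat q_e=(\tilde q_e-\xi)_+$ in place of $q^*_e$.

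By Hoeffding's inequality, with probability at least $1-\varepsilon$ we have $q^*_e-2\xi\le\hat q_e\le q^*_e$ for all $e$. In that case $\hat q\in\mathcal A(\mathbf p)$. Since $\mathrm{OPT}\ge p\max_ew_e$, we also have $w\cdot\hat q\ge(1-2\varepsilon)\mathrm{OPT}$. The degree bound holds regardless of the estimates. Equation (13) is piecewise linear and can be solved by sorting. ∎

### Proof of Theorem 2

Let $q^*$ be the marginals under the algorithm's tie-breaking rule. Put $c=\varepsilon/B$ and $R=\lceil\ln(1/\varepsilon)/c\rceil$, and let $Q$ be the union of the $R$ sampled matchings. Then
$$\pi_e:=\Pr[e\in Q]\ge1-\exp(-Rq_e)\ge(1-\varepsilon)\min(1,q_e/c),$$
where the last step uses concavity. For adjacent edges $e,f$,
$$\Pr[e,f\notin Q]=(1-q^*_e-q^*_f)^R\le\Pr[e\notin Q]\Pr[f\notin Q].$$
So their membership indicators have nonpositive covariance.

Let $H=\{e\in Q:q_e\ge c\}$, $L=\{e:0<q_e<c\}$ and $N=L\cap Q$. Let $y$ be the restriction of $q$ to $H$. For $e\in L$, put
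$$Z_e=\frac{(1-\varepsilon)q_e}{\pi_e}\,\mathbf 1[e\in Q]\le c,$$
and take $z$ from Lemma 6. Then $\mathbb E\,w\cdot(y+z)\ge(1-2\varepsilon)\,w\cdot q$.

For every outcome, the hypotheses of Theorem 5 hold with $c_v=c$ for all $v$. In particular, (10) holds because $Bc=\varepsilon\le1-y(v)$. Hence (14) holds again. ∎

## 7. Tightness

The lower bound $\Omega(1/(\varepsilon p))$ is due to Behnezhad [8]. We include a short proof to make the range of parameters explicit.

**Proposition 7.** Let $\varepsilon\le1/8$ and $p\le1/2$. There is an unweighted graph, with all edge probabilities equal to $p$, in which every subgraph of ratio at least $1-\varepsilon$ has maximum degree at least $1/(17\varepsilon p)$.

**Proof.** Since $1-p\ge1/2$, there is an integer $t\ge0$ with $\beta:=(1-p)^t\in[4\varepsilon,8\varepsilon]$. Attach $t$ private leaves to each vertex of a clique on $n$ vertices. Call a clique vertex *needy* if none of its leaf edges is realized. These events are independent and have probability $\beta$.

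Match every non-needy clique vertex to a leaf, and take a maximal matching on the needy vertices. With high probability the realized clique has no independent set larger than $O(\log n/p)$. So, as $n\to\infty$,
$$(1-\beta)n+\beta n/2-o(n)\le\mathrm{OPT}\le n.$$

Let $Q$ have maximum degree $D$. Every realized edge either touches a non-needy clique vertex or joins two needy vertices. So the expected maximum size of a realized matching in $Q$ is at most $(1-\beta)n+p\beta^2Dn/2$.

Ratio $1-\varepsilon$ allows a loss of at most $\varepsilon n\le\beta n/4$. This forces $p\beta D\ge1/2-o(1)$. Since $\beta\le8\varepsilon$, the claim follows for large $n$. ∎

When $p\le\varepsilon/\log^3(1/\varepsilon)$, the first term in Theorem 1 dominates. Theorem 1 and Proposition 7 then show that the optimal degree is $\Theta(1/(\varepsilon p))$. Whether this also holds for larger $p\le1/2$ remains open.
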